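\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{conj}[equation]{Conjecture}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\bH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\vep}{\varepsilon}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dist}{dist}
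\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title{On McMullen's trace problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
McMullen asked whether every large integer is the trace of a periodic continued fraction with absolutely bounded partial quotients. We prove that all but $N^{o(1)}$ integers $t\le N$ are traces when the partial quotients are allowed to be of size $(\log t)^{o(1)}$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of the Main Theorem}

For $A\ge2$, let $\G_A\subset\SL_2(\Z)$ be the semigroup of products
\begin{equation}\label{eq:word}
\begin{pmatrix}0&1\\1&a_1\end{pmatrix}
\begin{pmatrix}0&1\\1&a_2\end{pmatrix}\cdots
\begin{pmatrix}0&1\\1&a_{2k}\end{pmatrix},
\qquad 1\le a_j\le A.
\end{equation}
The lower right entry of \eqref{eq:word} is the denominator of the finite continued fraction $[a_1,\dots,a_{2k}]$, and is the subject of Zaremba's conjecture. The trace $t$ belongs to the periodic continued fraction $[\overline{a_1,\dots,a_{2k}}]$. It determines the field $\Q(\sqrt{t^2-4})$ of this number and the length of the associated closed geodesic on the modular surface. Define the {\bf multiplicity} of $t$ by
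$$
M_A(t):=\#\{\g\in\G_A:\tr\g=t\}.
$$
The following question grew out of \cite{McM09}. It is recorded in \cite[\S1.3]{BK14}, and in a sharper form in \cite[Conjecture 1.11]{BK18}.

\begin{conj}[McMullen; Bourgain--Kontorovich]\label{conj:M}
There is an $A$ such that $M_A(t)>0$ for every sufficiently large integer $t$.
\end{conj}

No congruence condition is needed, since $\G_2$ generates $\SL_2(\Z)$ as a group. We prove the following approximation to the conjecture. For $t\ge16$, put
$$
A(t):=\exp\big((\log\log t)^{2/3}\big),
$$
which grows more slowly than any power of $\log t$.

\begin{thm}\label{thm:main}
All but $N^{o(1)}$ integers $t\le N$ are traces of products \eqref{eq:word} whose partial quotients are at most $A(t)$. More precisely, for every $\vep>0$,
$$
\#\big\{16\le t\le N:\ M_{A(t)}(t)<t^{1-\vep}\big\}\ll_\vep N^{\vep}.
$$
\end{thm}

The point of the theorem is the size of the exceptional set. It is negligible inside any set of polynomial growth, whether or not that set has arithmetic structure.

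\begin{cor}
Suppose that $\mathcal T\subset\Z_{>0}$ has at least $N^c$ elements up to $N$, for some $c>0$ and all large $N$. Then almost every $t\in\mathcal T$ is the trace of an element of $\G_{A(t)}$.
\end{cor}

This applies, for example, to the values of an integer polynomial of any positive degree with positive leading coefficient, or to its values at primes.

\begin{rmk}
Theorem \ref{thm:main} falls short of Conjecture \ref{conj:M} in two ways. The bound $A(t)$ tends to infinity, and the exceptional set is not shown to be finite. We indicate in \S\ref{sec:ideas} where each loss occurs.
\end{rmk}

\begin{rmk}
For denominators, Bourgain and Kontorovich \cite{BK14} obtained $A=50$ with $O(N^{1-c/\log\log N})$ exceptions, and Huang \cite{Hua15} obtained density one with $A=5$. Building on work of Moshchevitin, Murphy and Shkredov \cite{MMS}, the recent preprints \cite{Shk26,Zha26} announce Zaremba's conjecture in full. These arguments use either the bilinear form $\langle\g_1\g_2e_2,e_2\rangle$ on pairs of vectors, or the parametrization of fractions with denominator $q$ by residues modulo $q$. Neither is available for traces, and we use none of these results.
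\end{rmk}

\begin{rmk}
For traces, Bourgain and Kontorovich \cite{BK17,BK18} proved levels of distribution, from which they obtained almost prime traces and low-lying fundamental geodesics. Kontorovich and Zhang \cite{KZ} proved density-one theorems for trace sets in the presence of cusps. They point out that the published methods do not yield even a positive proportion of traces for $\G_A$.
\end{rmk}

\subsection{Reformulation in Terms of Closed Geodesics}

Write $G=\SL_2(\R)$, $\G=\SL_2(\Z)$ and $X=\G\backslash G$. The {\bf height} of a point $z$ in the upper half plane $\bH$ is $\hgt(z):=\max_{\g\in\G}\operatorname{Im}\g z$. The function $\log\hgt$ is $1$-Lipschitz. For $H\ge1$, the points of height exceeding $H$ make up a proportion $3/(\pi H)$ of $\G\backslash\bH$.

\begin{lem}\label{lem:word}
If $\g\in\G$ has trace $t>2$ and $\hgt\le A/2$ on its axis, then $\g$ is conjugate in $\GL_2(\Z)$ to an element of $\G_A$.
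\end{lem}

\begin{proof}
By classical reduction theory, $\g$ is conjugate in $\GL_2(\Z)$ to a product \eqref{eq:word} with some $a_j\ge1$. For each $j$, a further conjugate has one fixed point in $(a_j,a_j+1)$ and the other in $(-1,0)$. Its axis reaches a height exceeding $a_j/2$.
\end{proof}

Our task is therefore to find closed geodesics of prescribed length which avoid the cusp.

\subsection{An Overview of the Key Ideas}\label{sec:ideas}

Suppose that a set $E$ of $N^{\vep}$ traces of size $N$ is missed. After shrinking $E$, we find a modulus $m$, a small power of $N$ with many prime factors, all of which split for every $t\in E$. Each geodesic with trace in $E$ is then represented by some $\g\in\G_0(m)$. For $r\mid m$, the dilation $z\mapsto rz$ takes the axis of $\g$ to another closed geodesic {\it of the same trace}. We show that for most $\g$, at least one of these dilates is low-lying.

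We cut the geodesic into short blocks and impose the height condition on one block at a time. The difficulty is that the conditions already imposed could be correlated with the next one. Up to bounded error, a geodesic of given trace is essentially determined by half of its length, so mixing alone cannot exclude this.

Call the new block together with its two neighbours the window $w$. Let $\beta^-$ and $\beta^+$ be the two remaining arcs, each slightly shorter than half of the geodesic. The correlation to be bounded has the bilinear shape
\begin{equation}\label{eq:bil}
\avg_\sigma f_\sigma(\beta^-)\,\psi_\sigma(w)\,g_\sigma(\beta^+),
\end{equation}
where $\sigma$ runs over pairs of dilates. We treat $f_\sigma$ and $g_\sigma$ as arbitrary bounded functions.

By positivity, a power of \eqref{eq:bil} is bounded by an average over long chains of geodesics in which consecutive members share an arc. All the unknown functions disappear, except at the two ends of the chain. Because $E$ is large, a given arc has many continuations, and a form of Linnik's basic lemma shows that they are nearly uniformly distributed. Hence the windows along the chain join up into what is essentially a random walk on $\G_0(m)\backslash\bH$. The two ends carry only $O(\log N)$ bits of information, whereas the dilates of the walk behave independently to high order. So the ends cannot predict the product of the $\psi_\sigma$ along the walk, and \eqref{eq:bil} is small.

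The size of $E$ is needed to supply the continuations. The growth of $A(t)$ is forced by the fact that $m$ has only $N^{o(1)}$ divisors, while one expects a geodesic to have bounded partial quotients with probability $N^{-c}$.

Several ingredients come from elsewhere. Separating two halves of a continued fraction by a central gap is the strategy of \cite{MMS}. Linnik's basic lemma for closed geodesics appears in \cite{ELMV}, and it is combined with expansion in \cite{EMV}. The proof of independence uses the cylinder intersection method of \cite{BNS}. The chain argument was suggested by the collapse of random groups above density one half (see \cite{Oll}), and the use of many dilates by the amplification step in \cite{CDT}.

\subsection{Outline of the Paper}

Section \ref{sec:prelim} lists the results we quote. In \S\ref{sec:ens} we construct a random closed geodesic and state a spacing estimate for it, whose proof is deferred to \S\ref{sec:spacing}. The independence of the dilates is established in \S\ref{sec:indep}. We bound \eqref{eq:bil} in \S\S\ref{sec:I}--\ref{sec:II} and deduce Theorem \ref{thm:main} in \S\ref{sec:proof}.

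\subsection*{Notation}
We fix $0<\vep<1$, take $N$ large in terms of $\vep$, and set
$$
n:=\log N,\qquad \eta:=\vep/100 .
$$
Implied constants may depend on $\vep$. The letter $C$ denotes an absolute constant, not always the same one. Quotients of $G$ carry their invariant probability measure. We write $\avg$ for an average over a finite set, $\E$ for expectation, $\tau$ for the divisor function, and $D=t^2-4$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Quoted Results}

\begin{enumerate}
\item[(Q1)] (Selberg \cite{Sel}.) On functions of mean zero on $\G_0(m)\backslash\bH$, the spectrum of the Laplacian lies in $[3/16,\infty)$.
\item[(Q2)] (\cite{GJ}; see also \cite{COU}.) For a prime $p\nmid M$, the Hecke operator on $L^2(\G_0(M)\backslash G)$, normalized as an average over $p+1$ points, has norm at most $2p^{-1/4}$ on functions of mean zero.
\item[(Q3)] (Large sieve \cite[Theorem 7.13]{IK}.) Summing over primitive characters of conductor at most $Q$, we have $\sum_\chi|\sum_{u\le U}a_u\chi(u)|^2\le(Q^2+U)\sum|a_u|^2$.
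\item[(Q4)] (Landau, Page; see \cite[Chapter 11]{MV}.) With at most one exception, the primitive quadratic characters of conductor at most $Q$ satisfy $L(1,\chi)\gg1/\log Q$.
\item[(Q5)] (Landreau \cite{Lan}.) For $u\ge1$, we have $\tau(u)^2\ll\sum_{d\mid u,\ d\le u^{1/40}}\tau(d)^C$.
\item[(Q6)] (Repeated Cauchy--Schwarz; see \cite[Appendix B]{GT}.) Let $x_1,\dots,x_\rho$ be independent random variables taking finitely many values, and let $F,h_1,\dots,h_\rho$ be real functions of them. If $|h_j|\le1$ and $h_j$ does not depend on $x_j$, then
$$
\Big|\E\, F\prod_jh_j\Big|^{2^\rho}\le\E\prod_{\omega\in\{0,1\}^\rho}F(x_1^{\omega_1},\dots,x_\rho^{\omega_\rho}),
$$
where $x_j^0,x_j^1$ are independent copies of $x_j$.
\end{enumerate}

\subsection{Low Geodesic Segments}

\begin{lem}\label{lem:low}
For $H\ge100$ and $L\ge0$, the set of $\G g\in X$ such that $\hgt(g\cdot ie^{-u})\le H$ for all $0\le u\le L$ has measure $\gg e^{-CL/H}$.
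\end{lem}

\begin{proof}
Consider
$$
g=\begin{pmatrix}1&\xi\\0&1\end{pmatrix}
\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix}
\begin{pmatrix}1&0\\v&1\end{pmatrix},
\qquad 0<\xi<1,\quad 1\le y\le2,\quad |v|\le1 .
$$
On this box Haar measure is comparable to $d\xi\,dy\,dv$, and the map to $X$ has bounded multiplicity. The point $g\cdot ie^{-u}$ is within distance $1$ of $\xi+iy'$, where $y'=ye^{-u}$. If its height exceeds $H$, then
$$
\frac{y'}{(q\xi-p)^2+q^2y'^2}>\frac H3
$$
for some coprime $p,q$ with $q\ge1$. This forces $q\le e^{L/2}$ and $|\xi-p/q|<3/(2Hq^2)$. Hence $p/q$ is a convergent of $\xi$, and one of the first $2L+3$ partial quotients of $\xi$ exceeds $H/2$. Given its predecessors, a partial quotient exceeds $H/2$ with Lebesgue probability at most $4/H$. The lemma follows.
\end{proof}

\section{Construction of the Ensemble}\label{sec:ens}

Let $E_0\subset[N,2N]$ be an arbitrary set of at least $N^\vep$ integers. We will show that $M_{A(t)}(t)\ge t^{1-\vep}$ for some $t\in E_0$. Theorem \ref{thm:main} then follows by summing over dyadic intervals.

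\subsection{The modulus $m$}

Put
$$
y:=n^{1/\eta},\qquad P:=\lfloor\eta n/\log 2y\rfloor\asymp n/\log n .
$$
Let $h(t)$ be the number of conjugacy classes of trace $t$ in $\G$.

\begin{lem}\label{lem:m}
There are a product $m\le N^\eta$ of $P$ distinct primes in $(y,2y]$, and a set $E\subset E_0$ with $|E|\ge N^{\vep/2}$, such that for every $t\in E$:
\begin{enumerate}
\item[(i)] $D$ is a nonzero square modulo each prime $p\mid m$;
\item[(ii)] $h(t)\gg N/n^3$;
\item[(iii)] if $f^2\mid D$, then $f\le N^{1-4\eta}$.
\end{enumerate}
\end{lem}

\begin{proof}
A real quadratic unit of norm one which exceeds $1$ exceeds $2.6$. So distinct $t\in[N,2N]$ give distinct fields $\Q(\sqrt D)$, and hence distinct primitive quadratic characters $\chi_t$, of conductor at most $Q:=4N^2$.

If (iii) fails, the conductor is at most $4N^{8\eta}$. This excludes at most $4N^{8\eta}$ values of $t$.

The number $h(t)$ is at least the narrow class number of discriminant $D$. Let $f$ be the conductor of the order of this discriminant. The class number formula gives
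$$
h(t)\ge\frac{\sqrt D}{\log t}\cdot\frac{\varphi(f)}{f}\,L(1,\chi_t).
$$
By (Q4), condition (ii) excludes at most one $t$.

Let $\varpi$ be the number of primes in $(y,2y]$. Call $t$ poor if $D$ is a nonzero square modulo fewer than $\varpi/4$ of them. Only $O(n)$ primes divide $D$, so a poor $t$ has $|\sum_{y<p\le2y}\chi_t(p)|\ge\varpi/3$. Apply (Q3) to the $u$-th power of this sum, where $u=\lfloor\log Q^2/\log2y\rfloor$. Since $9u/\varpi\le(2y)^{-1+2\eta}$, the number of poor $t$ is at most
$$
2Q^2u!\,\varpi^u(3/\varpi)^{2u}\le2Q^2(9u/\varpi)^u\le4yQ^{4\eta}\le N^{9\eta}.
$$

At least half of $E_0$ remains. Choose $P$ of the $\varpi$ primes at random. As $P=o(\varpi)$, each remaining $t$ satisfies (i) with probability at least $5^{-P}=N^{-o(1)}$. Some choice therefore works for at least $N^{\vep/2}$ values of $t$.
\end{proof}

Write $Y:=\G_0(m)\backslash G$ and $\cS:=\G_0(m)\backslash\bH$. The area of $\cS$ is $V\asymp m$. For $r\mid m$, the function $z\mapsto\hgt(rz)$ is defined on $\cS$, and
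$$
\pi_r:Y\to X,\qquad g\mapsto r^{-1/2}\diag(r,1)\,g,
$$
is well defined and measure preserving.

\subsection{The set of dilates $\cR$}

\begin{lem}\label{lem:code}
There is a set $\cR$ of $R:=\lfloor e^{P/70}\rfloor$ divisors of $m$ such that, for any distinct $r,r'\in\cR$, at least $P/8$ primes divide $r$ but not $r'$.
\end{lem}

\begin{proof}
Pick $R$ divisors independently and uniformly. By Hoeffding's inequality, a given ordered pair violates the condition with probability at most $e^{-P/32}$. Finally, $R^2e^{-P/32}<1$.
\end{proof}

\subsection{The random geodesic}

By Lemma \ref{lem:m}(i), a matrix in $\G$ of trace $t\in E$ has exactly two eigenlines modulo each $p\mid m$, and its centralizer preserves both. Hence $\G_0(m)$ has exactly $2^Ph(t)$ conjugacy classes of trace $t$.

Choose $t\in E$ uniformly, and then choose one of these classes uniformly, with representative $\g$. Each class has probability
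\begin{equation}\label{eq:classprob}
\ll\frac{n^3}{2^PN|E|}.
\end{equation}
Let $c:\R\to\bH$ parametrize the axis of $\g$ at unit speed, so that
$$
\g\, c(u)=c(u+L_t),\qquad L_t=2n+O(1).
$$
We choose the origin of the parameter uniformly modulo $L_t$. The only further arithmetic information we need about $c$ is the following estimate, which is proved in \S\ref{sec:spacing}.

\begin{prop}\label{prop:spacing}
Let $c'$ be an independent copy of $c$, and fix $C_0>0$. For $1\le L\le(1+\eta)n$,
$$
\E\ \#\big\{\delta\in\G_0(m):\ \dist(c(u),\delta c'(u))\le C_0\text{ for }u=0\text{ and }u=L\big\}\ll_{C_0}\frac{n^Ce^{-L}}{m}.
$$
\end{prop}

It is essential here that $L$ may exceed half of the length $L_t$.

\subsection{Blocks}

Let $b\ge10^4$ be an absolute constant, to be fixed at \eqref{eq:lambda}. Set
\begin{equation}\label{eq:params}
J:=2\big\lceil\exp((\log n)^{3/5})\big\rceil,\qquad T:=\frac{2n}J,\qquad H:=\frac{\exp((\log n)^{2/3})}{2e^{b+10}},
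\end{equation}
and choose an even integer $\ell$ with $b-1\le T/\ell\le b$. Thus $J$ and $H$ are $n^{o(1)}$, while $T=n^{1-o(1)}$ and $T=o(P)$.

For $1\le i\le J$, the {\bf block} $\beta_i=(z_{i,0},\dots,z_{i,\ell})$ is a random sequence in $\bH$, chosen in two stages.
\begin{enumerate}
\item The {\bf endpoints} $z_{i,0}$ and $z_{i,\ell}$ are uniform in the unit discs about $c((i-1)L_t/J)$ and $c(iL_t/J)$, respectively.
\item For $0<j<\ell$, the point $z_{i,j}$ is uniform in the unit disc about the point lying a fraction $j/\ell$ of the way from $z_{i,0}$ to $z_{i,\ell}$.
\end{enumerate}
All of these choices are made independently. We extend to all $i\in\Z$ by $\beta_{i+J}=\g\beta_i$.

Consecutive points are at distance at most $b+3$, and $\dist(z_{i,\ell},z_{i+1,0})\le2$. By convexity, every point of a block is within distance $2$ of the axis. Every point of the axis is within distance $b+10$ of a point of some block. Note also that a unit disc has area greater than $1$.

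For an interval $I\subset\Z$ with $|I|\le J$, let $\beta_I$ be the sequence of blocks $(\beta_i)_{i\in I}$, taken modulo the diagonal action of $\G_0(m)$. Let $\phi_I$ be the probability density of its $2|I|$ endpoints on $\G_0(m)\backslash\bH^{2|I|}$. We say that $I$ is {\bf regular}, for a given outcome, if the value of $\phi_I$ at that outcome satisfies
$$
e^{-T/100}\le Ve^{|I|T}\phi_I\le e^{T/100}.
$$

\begin{lem}\label{lem:regular}
If $1\le|I|\le J/2+2$, then $I$ is regular with probability $1-O(e^{-T/200})$.
\end{lem}

\begin{proof}
On the support of $\phi_I$, the last endpoint lies within distance $|I|T+O(1)$ of the first. These two determine each of the others up to a bounded distance. So the support has volume at most
\begin{equation}\label{eq:support}
C^JVe^{|I|T}.
\end{equation}
The lower bound therefore fails with probability at most $C^Je^{-T/100}$.

The expected value of $\phi_I$ is $\int\phi_I^2$. Write both factors as averages over independent geodesics $c,c'$ and unfold. A translate $\delta c'$ contributes at most $1$, and it contributes only if each of its endpoint discs meets the corresponding disc of $c$. Since the origins are uniform, Proposition \ref{prop:spacing} with $L=|I|T\le n+2T$ gives
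$$
\int\phi_I^2\ll n^Ce^{-|I|T}/V .
$$
By Markov's inequality, the upper bound fails with probability $\ll n^Ce^{-T/100}$.
\end{proof}

\subsection{Comparison with a random walk}\label{sec:walk}

By {\bf the walk} we mean the Markov chain on $\bH$ which jumps from $z$ to a uniform point of the disc of radius $b+10$ about $z$, or its projection to $\cS$. The {\bf stationary walk} starts from a uniform point of $\cS$. It can be written as $(gz_1,gz_2,\dots)$, where $g$ is uniform in $Y$ and the {\bf shape} $(z_1,z_2,\dots)$ is an independent walk in $\bH$ with $z_1=\sqrt{-1}$.

Fix an index $i$ and call $W=\{i-1,i,i+1\}$ the {\bf window}. Let $I^-$ consist of the $J/2-1$ indices preceding $W$, and $I^+$ of the $J/2-2$ indices following it. Together these three intervals form one full period. Write $\beta^\pm=\beta_{I^\pm}$. Let $\cE$ be the event that the five intervals $W$, $I^\pm$ and $I^\pm\cup W$ are regular. By Lemma \ref{lem:regular},
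\begin{equation}\label{eq:E}
\mathbb P(\cE)=1-O(e^{-T/200}).
\end{equation}

\begin{lem}\label{lem:dom}
\
\begin{enumerate}
\item[(a)] The law of $\beta_W$, restricted to the event that $W$ is regular, is at most $e^{T/25}$ times the law of the first $3\ell+3$ points of the stationary walk.
\item[(b)] Fix a sign. Condition on $\beta^\pm$ and lift it to $\bH$. Let $z$ be any point within distance $2$ of the endpoint of $\beta^\pm$ adjacent to the window, and list the points of the window starting from that side. Their conditional law, restricted to the event that $I^\pm$ and $I^\pm\cup W$ are regular, is at most $e^{T/25}$ times the law of the next $3\ell+3$ points of the walk from $z$.
\item[(c)] There is a fixed probability measure $\nu$ such that the conditional law of $\beta^-$, given $\beta_W$ and $\beta^+$, is at most $N^4\nu$.
\end{enumerate}
\end{lem}

\begin{proof}
We begin with (b). Given the endpoints of $\beta^\pm$, its other points are independent of the window. So the six endpoints of the window have conditional density $\phi_{I^\pm\cup W}/\phi_{I^\pm}$, which is at most $e^{-3T+T/50}$ on the stated event. Given these, each remaining point has density at most $1$. All steps, including the first one from $z$, have length at most $b+3$. A disc of radius $b+10$ has area at most $e^{b+12}$, so on such sequences the walk has density at least
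$$
e^{-(3\ell+3)(b+12)}\ge e^{-3T-T/50}.
$$
This proves (b). Part (a) follows in the same way from $\phi_W\le V^{-1}e^{-3T+T/100}$.

For (c), let $\nu$ be the law obtained by choosing the endpoints uniformly in the support of $\phi_{I^-}$, and then the other points by stage (2). This support has volume at most $N^2$, by \eqref{eq:support}. Given $c$ and the blocks in $W\cup I^+$, the endpoints of $\beta^-$ are uniform in their discs. The axis of a matrix in $\G$ of trace $t$ has height at most $t/2$, so the first disc covers its image in $\cS$ at most $O(N)$ times. The conditional density on the quotient is therefore $O(N)$. Averaging over $c$ gives (c).
\end{proof}

\section{Independence of the Dilates}\label{sec:indep}

\subsection{Mixing of High Order}

\begin{prop}\label{prop:mix}
Let $1\le v\ll\log n$. Let $r_0\in\cR$ and $r_1,\dots,r_v\in\cR\setminus\{r_0\}$, and let $\Phi_0,\dots,\Phi_v:X\to[-1,1]$ be measurable. Then
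$$
\bigg|\int_Y\prod_{j=0}^v\Phi_j\circ\pi_{r_j}-\int_X\Phi_0\int_Y\prod_{j=1}^v\Phi_j\circ\pi_{r_j}\bigg|\le e^{-T}.
$$
\end{prop}

\begin{proof}
{\it Step 1: choosing sets of primes.} Put $a=\lceil\sqrt v\,\rceil$, and split $r_1,\dots,r_v$ into at most $a$ groups of size at most $a$. For one group, classify the primes dividing $r_0$ according to which members of the group they divide. There are at most $2^a$ classes. Discard those containing fewer than $2^{-a}P/16$ primes; this removes at most $P/16$ primes.

By Lemma \ref{lem:code}, each member of the group is coprime to at least $P/16$ surviving primes. So it is coprime to the entire class of a random surviving prime with probability at least $1/16$. Hence there are $\lceil16\log a\rceil+1$ surviving classes such that each member is coprime to one of them.

Doing this for all groups gives a list of $\rho\ll\sqrt v\,\log(2v)$ classes. From them we select pairwise disjoint subsets $Q_1,\dots,Q_\rho$, each of size
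$$
q:=\lfloor2^{-a}P/(16\rho)\rfloor .
$$
All of these primes divide $r_0$. Each $r_j$ with $j\ge1$ is coprime to all the primes in at least one of the sets.

{\it Step 2: Cauchy--Schwarz.} Subtracting the mean and dividing by $2$, we may assume $\int\Phi_0=0$, at the cost of a factor $2$. View $X$ as the space of lattices $\Lambda\subset\R^2$ up to scaling. Then $Y$ is the space of lattices equipped with a line $l_p\subset\Lambda/p\Lambda$ for each $p\mid m$. Given $\Lambda$, these lines are independent and uniform. The map $\pi_r$ passes to the sublattice of vectors whose reduction lies in $l_p$ for all $p\mid r$.

Condition on $\Lambda$ and on the lines at the primes outside $\bigcup Q_j$. Apply (Q6) with $x_j=(l_p)_{p\in Q_j}$, and then remove the conditioning by H\"older's inequality. The $2^\rho$-th power of the integral we must bound is at most
\begin{equation}\label{eq:cube}
\E\prod_{\omega\in\{0,1\}^\rho}\Phi_0(\Lambda_\omega).
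\end{equation}
Here we take a uniform lattice in $X$ with two independent lines $l_p^0,l_p^1$ for each $p\in\bigcup Q_j$, and $\Lambda_\omega$ is the sublattice cut out by the lines $l_p^{\omega_j}$, $p\in Q_j$.

{\it Step 3: the cube average.} Condition on the set of primes at which the two lines coincide. At those primes all the $\Lambda_\omega$ pass to the same sublattice, which is again uniform in $X$. So we may delete these primes. We are left with sets $Q_j'\subset Q_j$ on which the two lines form a uniform pair of distinct lines. Outside an event of probability $\rho\,2^qy^{-q/2}\le\rho\,2^{-q}$, we have $|Q_j'|\ge q/2$ for all $j$.

Let $\kappa_j$ be the analogue of \eqref{eq:cube} formed with $Q_1',\dots,Q_j'$ and distinct lines. Thus $\kappa_0=\int\Phi_0=0$ and $|\kappa_j|\le1$. The integrand $\Psi$ of $\kappa_{j-1}$ is a function on the space of lattices with an ordered pair of distinct lines at each prime of $Q_1'\cup\dots\cup Q'_{j-1}$. If $M$ is the product of these primes, then this space is $\G_0(M^2)\backslash G$ up to conjugation. We have
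$$
\kappa_j=\Big\langle\Psi,\ \prod_{p\in Q_j'}\mathsf S_p\,\Psi\Big\rangle,
$$
where $\mathsf S_p$ averages over the lattices at distance two in the tree at $p$. In terms of the normalized Hecke operator $\mathsf H_p$,
$$
\mathsf S_p=\big((p+1)\mathsf H_p^2-1\big)/p .
$$
Since $p>y$, (Q2) shows that $\mathsf S_p$ has norm at most $1/2$ on functions of mean zero. Hence $|\kappa_j|\le\kappa_{j-1}^2+2^{-q/2}$, and so $|\kappa_\rho|\le\rho\,2^{-q/2}$.

The quantity in the proposition is therefore at most $2(2\rho\,2^{-q/2})^{2^{-\rho}}$. Finally,
$$
q\,2^{-\rho}\ge n\exp\big(-O(\sqrt{\log n}\,\log\log n)\big),
$$
and by \eqref{eq:params} the ratio of the right side to $T$ tends to infinity.
\end{proof}

\subsection{Many Dilates of a Window Are Low}

For $r\in\cR$, let $\chi_i(r)$ be the indicator of the event that $\hgt(rz)\le H$ for every point $z$ of $\beta_i$. It depends only on $i$ modulo $J$.

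\begin{lem}\label{lem:local}
There is an absolute constant $C_1$ such that, for each $i$, with probability $1-O(e^{-T/200})$ we have
$$
\avg_{r\in\cR}\chi_{i-1}(r)\chi_i(r)\chi_{i+1}(r)\ge\theta:=e^{-C_1T/H}.
$$
\end{lem}

\begin{proof}
Call a shape $(z_1,\dots,z_{3\ell+3})$ straight if it lies within distance $2$ of a geodesic segment of length $4T$. The window is always straight. For a straight shape, let $\Phi$ be the indicator of the set of $\G g\in X$ with $\hgt(gz_j)\le H$ for all $j$. By Lemma \ref{lem:low}, the invariance of the measure, and $T/H\to\infty$, we have $\int\Phi\ge2\theta$ for a suitable $C_1$.

By Proposition \ref{prop:mix} with $v=1$, the variance of $\avg_r\Phi\circ\pi_r$ on $Y$ is at most $1/R+e^{-T}\le2e^{-T}$. So the stationary walk is straight and violates the inequality with probability at most $2e^{-T}\theta^{-2}$. Now apply Lemmas \ref{lem:regular} and \ref{lem:dom}(a).
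\end{proof}

\section{Bilinear Analysis I: One Window}\label{sec:I}

Let $w$ be a sequence of $3\ell+3$ points of $\cS$, divided into three consecutive runs $w',w'',w'''$ of equal length. For a run $w'$, let $\chi(w',r)$ be the indicator that $\hgt(rz)\le H$ at all of its points. Throughout \S\S\ref{sec:I}--\ref{sec:II} we fix one of the two choices
\begin{equation}\label{eq:u}
u(w,r):=1\qquad\text{or}\qquad u(w,r):=\chi(w',r)\chi(w''',r).
\end{equation}
For $\sigma=(r,r')\in\cR^2$, define
\begin{equation}\label{eq:psi}
\psi_\sigma(w):=u(w,r)\,u(w,r')\,\big(\chi(w'',r)-\chi(w'',r')\big).
\end{equation}
This is unchanged when $w$ is reversed, and it changes sign when $r$ and $r'$ are exchanged.

Let $k$ be the least even integer exceeding $5000\,n/P$, so that $k\ll\log n$. A tuple $\boldsymbol\sigma=(\sigma_1,\dots,\sigma_k)$ has $2k$ entries from $\cR$. Call it {\bf generic} if, for some $j$, each of the two entries of $\sigma_j$ occurs only once in the tuple. In a tuple which is not generic, at least $k/2$ entries repeat an earlier one. The proportion of such tuples is therefore at most
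\begin{equation}\label{eq:nongeneric}
2^{2k}(2k/R)^{k/2}\le N^{-16}.
\end{equation}

Give $\cS$ its probability measure. Define an operator on $L^2(\cS)$ by
$$
\mathsf T_{\boldsymbol\sigma}F(z):=\E\Big[F(z_{3\ell+3})\prod_{j=1}^k\psi_{\sigma_j}(z_1,\dots,z_{3\ell+3})\Big],
$$
where $z,z_1,z_2,\dots$ is the walk from $z$.

\begin{prop}\label{prop:T}
If $\boldsymbol\sigma$ is generic, then $\|\mathsf T_{\boldsymbol\sigma}\|\le e^{-T/5}$.
\end{prop}

\begin{proof}
Write $\mathsf T=\mathsf T_{\boldsymbol\sigma}$. We bound one matrix coefficient, and then show that $\mathsf T$ is close to an operator of rank one.

The number $\langle1,\mathsf T1\rangle$ is the mean of $\prod\psi_{\sigma_j}$ over the stationary walk. Fix the shape. There are then indicator functions $\Phi,\Psi$ on $X$ such that, as a function of $g\in Y$,
$$
\psi_{(r,r')}=(\Phi\circ\pi_r)(\Psi\circ\pi_{r'})-(\Psi\circ\pi_r)(\Phi\circ\pi_{r'}).
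$$
Single out a pair $\sigma_j$ whose entries occur only once, and expand the other factors into $2^{k-1}$ monomials. For each monomial, apply Proposition \ref{prop:mix} twice to each of the two terms of $\psi_{\sigma_j}$. The main terms cancel, leaving
\begin{equation}\label{eq:mean}
|\langle1,\mathsf T1\rangle|\le2^{k+1}e^{-T}.
\end{equation}

Let $\mathsf A$ be the transition operator of the walk. It is self-adjoint, and we write $\lambda$ for its norm on functions of mean zero. A spherical function with Laplace eigenvalue at least $3/16$ is $O(e^{-x/4})$ at distance $x$. So (Q1) gives $\lambda\le Ce^{-b/4}$. We fix $b$ so large that
\begin{equation}\label{eq:lambda}
2\lambda\le e^{-0.24\,b}.
\end{equation}

For the first choice in \eqref{eq:u}, let $\Omega=\cS$. For the second, let $\Omega$ be the set of $z$ with $\hgt(rz)\le H$ for all entries $r$ of $\boldsymbol\sigma$. In both cases the complement of $\Omega$ has measure at most $2k/H\le1/4$. Let $\mathsf M$ be multiplication by $\one_\Omega$, and put $\mathsf B=\mathsf{MAM}$. By the Markov property,
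$$
\mathsf T=\mathsf{UDU},\qquad\mathsf U=(\mathsf{AM})^{\ell+1}=\mathsf A\mathsf B^\ell .
$$
Here $\mathsf D$ accounts for the middle run. It satisfies $|\mathsf DF|\le\mathsf A^{\ell+1}|F|$, so $\|\mathsf D\|\le1$.

The self-adjoint contraction $\mathsf B$ is the sum of an operator of rank one and an operator of norm at most $\lambda$. Its spectral subspace outside $[-\lambda,\lambda]$ thus has dimension at most one. Hence there is a contraction $\mathsf U_0$ of rank at most one with $\|\mathsf U-\mathsf U_0\|\le\lambda^\ell$. We have $\mathsf U_0\mathsf D\mathsf U_0=\alpha\mathsf U_0$ for a scalar $\alpha$, and so
\begin{equation}\label{eq:rankone}
\|\mathsf T-\alpha\mathsf U_0\|\le2\lambda^\ell .
\end{equation}
Since $\ell$ is even, Jensen's inequality gives
$$
\langle1,\mathsf U1\rangle=\langle\one_\Omega,\mathsf B^\ell\one_\Omega\rangle\ge\langle\one_\Omega,\mathsf A\one_\Omega\rangle^\ell\ge2^{-\ell}.
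$$
Thus $\langle1,\mathsf U_01\rangle\ge2^{-\ell-1}$. Testing \eqref{eq:rankone} against the constant function and using \eqref{eq:mean} bounds $\alpha$. We obtain
$$
\|\mathsf T\|\le2^{\ell+1}\big(2^{k+1}e^{-T}+2\lambda^\ell\big)+2\lambda^\ell .
$$
By \eqref{eq:lambda} and $T/b\le\ell\le T/(b-1)$, this is at most $e^{-T/5}$.
\end{proof}

\section{Bilinear Analysis II: Chains of Geodesics}\label{sec:II}

We return to the setting of \S\ref{sec:walk}.

\begin{prop}\label{prop:bilinear}
For each $\sigma\in\cR^2$, let $f_\sigma$ and $g_\sigma$ be measurable functions with values in $[-1,1]$, and set
$$
\Xi:=\avg_{\sigma\in\cR^2}f_\sigma(\beta^-)\,\psi_\sigma(\beta_W)\,g_\sigma(\beta^+).
$$
Then
$$
\Theta:=\E\big(|\Xi|\one_\cE\big)\le\exp\Big(-\frac n{10Jk}\Big).
$$
\end{prop}

\begin{proof}
{\it Step 1: passing to a chain.} Let $\zeta=\one_\cE\operatorname{sgn}\Xi$. This random variable does not depend on $\sigma$. Define a contraction between the $L^2$ spaces of the laws of $\beta^+$ and $\beta^-$ by
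$$
\mathsf K_\sigma F:=\E\big[\zeta\,\psi_\sigma(\beta_W)F(\beta^+)\,\big|\,\beta^-\big].
$$
Its adjoint is given by the same formula with $\beta^+$ and $\beta^-$ exchanged. We have
$$
\Theta=\avg_\sigma\langle f_\sigma,\mathsf K_\sigma g_\sigma\rangle\le\avg_\sigma\|\mathsf K_\sigma^*f_\sigma\|.
$$
Put $s=40J$, so that $sT=80n$. Apply Jensen's inequality, first to the average and then to the spectral measure of $f_\sigma$, which has mass at most $1$. This gives
\begin{equation}\label{eq:power}
\Theta^s\le\avg_\sigma\big\langle f_\sigma,(\mathsf K_\sigma\mathsf K_\sigma^*)^{s/2}f_\sigma\big\rangle .
\end{equation}

To interpret the right side, let $\omega_1$ be an outcome of the entire construction in \S\ref{sec:ens}. Obtain $\omega_2$ by resampling conditionally on $\beta^+$, then $\omega_3$ from $\omega_2$ by resampling conditionally on $\beta^-$, and so on alternately up to $\omega_s$. For $0<j<s$, let $S_j$ be the arc shared by $\omega_j$ and $\omega_{j+1}$. Put $S_0=\beta^-(\omega_1)$ and $S_s=\beta^-(\omega_s)$. Let $w_j$ be the window of $\omega_j$, projected to $\cS$ and listed from $S_{j-1}$ towards $S_j$. The right side of \eqref{eq:power} equals $\E\,[Z\prod_j\zeta(\omega_j)]$, where
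$$
Z:=\avg_\sigma f_\sigma(S_0)f_\sigma(S_s)\prod_{j=1}^s\psi_\sigma(w_j).
$$
Since $k$ is even, H\"older's inequality gives
\begin{equation}\label{eq:holder}
\Theta^{sk}\le\E\Big[Z^k\prod_{j=1}^s\one_\cE(\omega_j)\Big].
\end{equation}

{\it Step 2: replacing the chain by the walk.} The integrand in \eqref{eq:holder} is nonnegative, so we may drop conditions and enlarge the measure. For $\omega_1$, keep only the condition that $W$ is regular. For $\omega_j$ with $j\ge2$, keep only the regularity of the interval indexing $S_{j-1}$ and of its union with $W$. The remaining conditions involve neither $S_0$ nor $S_s$.

Given all the other data, $S_0$ and $S_s$ are independent, and by the proof of Lemma \ref{lem:dom}(c) each has law at most $N^4\nu$. At the cost of a factor $N^8$, we may thus take them to have law $\nu$, independently of each other and of the windows.

Next, the last point of $w_{j-1}$ is within distance $2$ of the adjacent endpoint of $S_{j-1}$. So by Lemma \ref{lem:dom}(b), the restricted law of $w_j$, given the past of the chain, is at most $e^{T/25}$ times the law of the walk continued from that point. Apply this for $j=s,s-1,\dots,2$, and then apply Lemma \ref{lem:dom}(a) to $w_1$. At the cost of a factor $e^{sT/25}$, the concatenation $w_1\cdots w_s$ is replaced by the stationary walk.

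{\it Step 3: evaluation.} Under the new measure, expand $Z^k$ as an average over tuples $\boldsymbol\sigma$. The factors involving $S_0$ and $S_s$ separate, and their expectations have modulus at most $1$. By the Markov property, Proposition \ref{prop:T} and \eqref{eq:nongeneric},
$$
\Theta^{sk}\le N^8e^{sT/25}\avg_{\boldsymbol\sigma}\big|\langle1,\mathsf T_{\boldsymbol\sigma}^s1\rangle\big|
\le N^{11.2}\big(e^{-sT/5}+N^{-16}\big)\le N^{-4}.
$$
As $sk=40Jk$, this is the claim.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, given Proposition \ref{prop:spacing}]
For $\cI\subset\Z/J\Z$, let
$$
\mu(\cI):=\avg_{r\in\cR}\prod_{i\in\cI}\chi_i(r)
$$
be the proportion of dilates which are low on all the blocks in $\cI$. Starting from $\mu(\emptyset)=1$, we add the indices one at a time, first all the even ones and then all the odd ones. When $i$ is added to $\cI$, either neither or both of its neighbours lie in $\cI$. Make the corresponding choice in \eqref{eq:u}, and abbreviate $u(r)=u(\beta_W,r)$.

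For $\sigma=(r,r')$, let $f_\sigma$ be the product of $\chi_j(r)$ over those $j\in I^-$ which lie in $\cI$ modulo $J$. Define $g_\sigma$ in the same way using $I^+$. By \eqref{eq:psi}, the quantity in Proposition \ref{prop:bilinear} is
\begin{equation}\label{eq:Xi}
\Xi=\mu(\cI\cup\{i\})\avg_{r'}u(r')-\mu(\cI)\avg_{r'}u(r')\chi_i(r').
\end{equation}

Put $\xi=\exp(-n/(20Jk))$. By that proposition, Markov's inequality and \eqref{eq:E}, we have $|\Xi|\le\xi$ outside an event of probability $\xi+O(e^{-T/200})$. By Lemma \ref{lem:local}, the last average in \eqref{eq:Xi} is at least $\theta$ outside an event of probability $O(e^{-T/200})$. Since $u\le1$, it follows that with probability $1-o(1)$,
$$
\mu(\cI\cup\{i\})\ge\theta\,\mu(\cI)-\xi
$$
at each of the $J$ steps. In that case
$$
\mu(\Z/J\Z)\ge\theta^J-J\xi=\exp\Big(-\frac{2C_1n}H\Big)-J\exp\Big(-\frac n{20Jk}\Big)>0,
$$
because $H/(Jk)\to\infty$ by \eqref{eq:params}.

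So with probability at least $1/2$, some $r\in\cR$ satisfies $\hgt(rz)\le H$ at every point of every block. The matrix
$$
\g_r:=\diag(r,1)\,\g\,\diag(r,1)^{-1}
$$
lies in $\G$ and has trace $t$. On its axis, $\hgt\le e^{b+10}H\le A(t)/2$.

It remains to count. There are $t\in E$ and $r\in\cR$ such that this $r$ works for at least $2^Ph(t)/(2R)$ classes of trace $t$ in $\G_0(m)$. Conjugation by $\diag(r,1)$ maps $\G_0(m)$ onto a subgroup of $\G$ which is again the stabilizer of one line modulo each $p\mid m$. Each $\G$-class of trace $t$ contains $2^P$ classes of this subgroup. The matrices $\g_r$ therefore represent at least $h(t)/(2R)$ classes in $\G$, and at least half as many in $\GL_2(\Z)$. By Lemma \ref{lem:word} and Lemma \ref{lem:m}(ii),
$$
M_{A(t)}(t)\ge\frac{h(t)}{4R}\ge N^{1-o(1)}\ge t^{1-\vep}.
$$
This is the assertion made at the start of \S\ref{sec:ens}.
\end{proof}

\section{The Spacing Estimate}\label{sec:spacing}

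We now prove Proposition \ref{prop:spacing}. The argument is a version of Linnik's basic lemma; compare \cite{ELMV}. The customary loss of $N^{o(1)}$ is not acceptable here, since even $2^P$ is much larger than $e^T$. We must therefore keep the exact local factors at the primes dividing $m$, and we must average the divisor function.

For $\g,\g'\in\G_0(m)$ with traces $t,t'\in E$, put $D'=t'^2-4$, $x=\tr(\g\g')$, and
$$
\Delta:=\tr(\g\g'\g^{-1}\g'^{-1})-2=-\det(\g\g'-\g'\g).
$$
By Fricke's identity, $\Delta$ is a monic quadratic polynomial in $x$, with
\begin{equation}\label{eq:fricke}
4\Delta=(2x-tt')^2-DD'.
\end{equation}
Pairs $(\g,\g')$ are counted up to simultaneous conjugation by $\G_0(m)$.

\subsection{Pairs with Given Traces}

\begin{lem}\label{lem:pairs}
Fix $t,t',x$ with $\Delta\ne0$. If there is a pair with these invariants, then $m\mid\Delta$, and the number of such pairs is at most
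$$
2^{P+1}f\,\tau(|\Delta|/m)^2
$$
for some positive integer $f$ with $f^2\mid D$, $f^2\mid D'$ and $f^4\mid\Delta$.
\end{lem}

\begin{proof}
Since $\Delta\ne0$, the matrices $1,\g,\g',\g\g'$ form a basis of $M_2(\Q)$, with a multiplication table determined by $t,t',x$. By the Skolem--Noether theorem, all the pairs in question are conjugate under $\GL_2(\Q)$ to one of them, which we fix. Each pair then corresponds to a lattice in $\Q^2$, up to scaling, together with a line modulo each $p\mid m$, all invariant under the fixed pair. These data determine the pair up to two possibilities, according to orientation. It suffices to count the data at each prime $p$.

Put $v=v_p(\Delta)$. The invariant $\Z_p$-lattices, up to scaling, form a subtree of the Bruhat--Tits tree. If two of its vertices are at distance $j$, then $\g$ and $\g'$ are simultaneously triangular modulo $p^j$. So the subtree has diameter at most $v$.

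Write $\g$ and $\g'$ in a basis of a given lattice. Define the depth of that vertex as the least valuation among the off-diagonal entries, and the differences of the diagonal entries, of the two matrices. Equivalently, it is the largest $j$ such that each matrix is a scalar plus $p^j$ times an integral matrix. Invariant vertices have depth at least $0$. Along any line in the tree, the depth is a minimum of affine functions with integer slopes, and so it is concave.

Let $e\ge0$ be the maximal depth. Then $p^{2e}\mid D$, $p^{2e}\mid D'$ and $p^{4e}\mid\Delta$. By concavity, the vertices of depth $e$ form a subtree, and every invariant vertex is within distance $e$ of it.

This deepest subtree is a path. Indeed, at one of its vertices write $\g$ and $\g'$ as scalars plus $p^e$ times integral matrices. A neighbour of depth $e$ corresponds to a common eigenline of these integral matrices modulo $p$. Three such lines would make both of them scalar modulo $p$, contradicting the maximality of $e$.

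The number of invariant vertices is thus at most $v+1$ if $e=0$, and at most $3p^e(v+1)\le p^e(v+1)^2$ if $e\ge1$. If $p\mid m$, then $p\nmid D$ and $e=0$. In that case a lattice with a line is an oriented edge of the path, and there are at most $2v=2(v_p(\Delta/m)+1)$ of these. Multiply over all $p$, and take $f=\prod p^e$.
\end{proof}

\subsection{Summing over the Third Trace}

\begin{lem}\label{lem:sum}
Let $t,t'\in E$ and $1\le L\le(1+\eta)n$. The number of pairs with traces $t,t'$ and $0<|\Delta|\ll N^4e^{-L}$ is
$$
\ll n^C\,4^PN^2e^{-L}/m .
$$
\end{lem}

\begin{proof}
By \eqref{eq:fricke}, $x$ lies in one of two intervals of length $K\asymp N^2e^{-L}$, and $K\gg N^{1-\eta}$. By Lemma \ref{lem:pairs}, it is enough to prove that
\begin{equation}\label{eq:goal}
\sum_{f^2\mid(D,D')}f\sum_{x:\ mf^4\mid\Delta}\tau(|\Delta|/m)^2\ll n^C\,2^PK/m,
\end{equation}
where $x$ runs over such an interval and $0<|\Delta|\ll N^4$. Note that $(f,m)=1$.

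Let $\varrho(Q)$ be the number of roots $x$ of $\Delta$ modulo $Q$. As for any monic quadratic, $\varrho(p^j)\le2p^{\lfloor j/2\rfloor}$. For $p\mid m$ the discriminant $DD'$ is a unit modulo $p$, so $\varrho(p^j)\le2$.

{\it The range $f>N^{1/100}$.} By \eqref{eq:fricke}, we have $f^2\mid2x-tt'$. Hence there are $\ll2^P(K/(mf^2)+1)$ values of $x$. By the divisor bound and Lemma \ref{lem:m}(iii), this range contributes
$$
\ll N^{o(1)}\big(N^{-1/100}K/m+N^{1-4\eta}\big)\ll K/m .
$$

{\it The range $f\le N^{1/100}$.} Apply (Q5) to $|\Delta|/m$. This introduces a divisor $d\ll N^{1/10}$, and the condition $Q\mid\Delta$ for $Q=\operatorname{lcm}(md,f^4)$. Since $Q\le K$, this range contributes
$$
\ll K\sum_{f,d}f\,\tau(d)^C\frac{\varrho(Q)}Q .
$$
We bound the sum by an Euler product over $p\le N$. For $p\mid m$, the factor is at most $\frac2p(1+O(1/p))$. For $p\nmid m$, consider the term with $p^a\,\|\,f$ and $p^{a'}\,\|\,d$, and put $j=\max(4a,a')$. If $j\ge1$, this term is at most
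$$
2(a'+1)^Cp^{a-\lceil j/2\rceil}\le2(j+1)^Cp^{-\lceil j/4\rceil}.
$$
So the factor is $1+O(1/p)$. The product is $\ll n^C2^P/m$, which proves \eqref{eq:goal}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:spacing}}

Consider a pair $(\g,\g')$. Conjugate in $G$ so that $\g$ is diagonal, with axis $u\mapsto ie^u$. Let $\g'_{12}$ and $\g'_{21}$ be the off-diagonal entries of $\g'$ in these coordinates. A direct computation gives $\Delta=-\g'_{12}\g'_{21}D$ and
$$
\sinh\dist\big(ie^u,\text{axis of }\g'\big)=|\alpha e^u+\alpha'e^{-u}|,
\qquad\alpha=\frac{\g'_{21}}{\sqrt{D'}},\quad\alpha'=-\frac{\g'_{12}}{\sqrt{D'}}.
$$
Thus $\alpha\alpha'=\Delta/(DD')$, which is at least $-1/4$ by \eqref{eq:fricke}. It follows that whenever the distance is at most $C_0$, both $|\alpha|e^u$ and $|\alpha'|e^{-u}$ are bounded. This has two consequences.
\begin{enumerate}
\item If the distance is at most $C_0$ at two parameters differing by $L$, then $|\Delta|\ll N^4e^{-L}$.
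\item If $\Delta\ne0$, then $|\alpha\alpha'|\gg N^{-4}$, and the distance is at most $C_0$ only for $u$ in an interval of length $O(n)$.
\end{enumerate}
If $\Delta=0$, then $\g$ and $\g'$ share a fixed point. They then share both fixed points and define the same field. As in the proof of Lemma \ref{lem:m}, this gives $t=t'$, and hence $\g'=\g^{\pm1}$.

Now fix the representatives $\g,\g'$ underlying $c,c'$, and integrate over the two origins. Group the elements $\delta$ into double cosets $\langle\g\rangle\delta\langle\g'\rangle$, and unfold each one. If the axes of $\g$ and $\delta\g'\delta^{-1}$ differ, the origins then range over $\R^2$, and by (2) the integral is $O(n)$. If the axes coincide, the origins range over $[0,L_t]\times\R$, and the integral is again $O(n)$.

The index of $\langle\g\rangle$ in its centralizer is $O(n)$, and likewise for $\g'$. So each conjugacy class of pairs $(\g,\delta\g'\delta^{-1})$ arises from $O(n^2)$ double cosets. By (1), Lemma \ref{lem:sum} and \eqref{eq:classprob}, the expectation in Proposition \ref{prop:spacing} is
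$$
\ll n^C\bigg(\frac{|E|^2\,4^PN^2e^{-L}/m}{(2^PN|E|)^2}+\frac1{N|E|}\bigg),
$$
where the second term accounts for $\Delta=0$. Since $me^L\le N^{1+2\eta}\le N|E|$, both terms are $\ll n^Ce^{-L}/m$. This proves Proposition \ref{prop:spacing}, and with it Theorem \ref{thm:main}. \qed

\begin{thebibliography}{ELMV12}

\bibitem[BNS92]{BNS} L.~Babai, N.~Nisan, and M.~Szegedy. Multiparty protocols, pseudorandom generators for logspace, and time-space trade-offs. {\em J. Comput. System Sci.}, 45:204--232, 1992.

\bibitem[BK14]{BK14} J.~Bourgain and A.~Kontorovich. On Zaremba's conjecture. {\em Ann. of Math. (2)}, 180:137--196, 2014.

\bibitem[BK17]{BK17} J.~Bourgain and A.~Kontorovich. Beyond expansion II: low-lying fundamental geodesics. {\em J. Eur. Math. Soc.}, 19:1331--1359, 2017.

\bibitem[BK18]{BK18} J.~Bourgain and A.~Kontorovich. Beyond expansion IV: traces of thin semigroups. {\em Discrete Anal.}, 2018. arXiv:1310.7190.

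\bibitem[CDT25]{CDT} F.~Calegari, V.~Dimitrov, and Y.~Tang. The unbounded denominators conjecture. {\em J. Amer. Math. Soc.}, 38, 2025.

\bibitem[COU01]{COU} L.~Clozel, H.~Oh, and E.~Ullmo. Hecke operators and equidistribution of Hecke points. {\em Invent. Math.}, 144:327--351, 2001.

\bibitem[ELMV12]{ELMV} M.~Einsiedler, E.~Lindenstrauss, Ph.~Michel, and A.~Venkatesh. The distribution of closed geodesics on the modular surface, and Duke's theorem. {\em Enseign. Math.}, 58:249--313, 2012.

\bibitem[EMV13]{EMV} J.~Ellenberg, Ph.~Michel, and A.~Venkatesh. Linnik's ergodic method and the distribution of integer points on spheres. In {\em Automorphic representations and $L$-functions}, pages 119--185. Tata Inst. Fund. Res., 2013.

\bibitem[GJ78]{GJ} S.~Gelbart and H.~Jacquet. A relation between automorphic representations of $\GL(2)$ and $\GL(3)$. {\em Ann. Sci. \'Ecole Norm. Sup.}, 11:471--542, 1978.

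\bibitem[GT10]{GT} B.~Green and T.~Tao. Linear equations in primes. {\em Ann. of Math. (2)}, 171:1753--1850, 2010.

\bibitem[Hua15]{Hua15} S.~Huang. An improvement to Zaremba's conjecture. {\em Geom. Funct. Anal.}, 25:860--914, 2015.

\bibitem[IK04]{IK} H.~Iwaniec and E.~Kowalski. {\em Analytic number theory}. Amer. Math. Soc., 2004.

\bibitem[KZ22]{KZ} A.~Kontorovich and X.~Zhang. On length sets of subarithmetic hyperbolic manifolds. arXiv:2201.10955.

\bibitem[Lan89]{Lan} B.~Landreau. A new proof of a theorem of van der Corput. {\em Bull. London Math. Soc.}, 21:366--368, 1989.

\bibitem[McM09]{McM09} C.~T. McMullen. Uniformly Diophantine numbers in a fixed real quadratic field. {\em Compos. Math.}, 145:827--844, 2009.

\bibitem[MV07]{MV} H.~L. Montgomery and R.~C. Vaughan. {\em Multiplicative number theory I. Classical theory}. Cambridge Univ. Press, 2007.

\bibitem[MMS22]{MMS} N.~Moshchevitin, B.~Murphy, and I.~Shkredov. On Korobov bound concerning Zaremba's conjecture. arXiv:2212.14646.

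\bibitem[Oll04]{Oll} Y.~Ollivier. Sharp phase transition theorems for hyperbolicity of random groups. {\em Geom. Funct. Anal.}, 14:595--679, 2004.

\bibitem[Sel65]{Sel} A.~Selberg. On the estimation of Fourier coefficients of modular forms. In {\em Proc. Sympos. Pure Math. VIII}, pages 1--15. Amer. Math. Soc., 1965.

\bibitem[Shk26]{Shk26} I.~D. Shkredov. On some results of Korobov and Larcher and Zaremba's conjecture. arXiv:2603.14116.

\bibitem[Zha26]{Zha26} X.~Zhang. Expansion in $\SL_2(\Z/q\Z)$ and Zaremba's conjecture. arXiv:2605.02518.

\end{thebibliography}

\end{document}
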